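# Quantile shares are universally feasible: short proofs with and without the Erdős Matching Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Babichenko, Feldman, Holzman and Narayan proved that the $\frac1{2e}$-quantile share is feasible for all monotone valuations, assuming a case of the rainbow Erdős Matching Conjecture. We give a one-paragraph proof of this implication, with the optimal constant. We then show that their conclusion needs no conjecture: a greedy rule gives every agent her $\frac15$-quantile share. The proof is self-contained and rests on one elementary inequality.

## 1. Introduction

There are $n\ge2$ agents and a set $[m]$ of indivisible goods. Agent $i$ has a monotone valuation $v_i:2^{[m]}\to\mathbb R_+$. An *allocation* is a partition $(S_1,\dots,S_n)$ of $[m]$ into possibly empty bundles.

Throughout, $p=1/n$, and $X\subseteq[m]$ contains each good independently with probability $p$. For $q\in(0,1]$, the *$q$-quantile share* of agent $i$ is

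$$\tau_q(v_i)=\min\{t:\ \mathbb P[v_i(X)\le t]\ge q\}.$$

An allocation is *$q$-fair* if $v_i(S_i)\ge\tau_q(v_i)$ for every $i$. The share is *universally feasible* if every profile of monotone valuations has a $q$-fair allocation.

### Previous results

Babichenko, Feldman, Holzman and Narayan [1] introduced these shares. They observed that $q=1/n$ is universally feasible, and that no $q>(1-1/n)^{n-1}$ is. Their main theorem assumes the following case of the rainbow Erdős Matching Conjecture.

**Conjecture R** ([1, Conjecture 2]). *Fix $n$, let $k$ be sufficiently large, and put $M=(k+1)n$. If $\mathcal F_1,\dots,\mathcal F_n\subseteq\binom{[M]}k$ admit no pairwise disjoint sets $K_i\in\mathcal F_i$, then*

$$\min_i|\mathcal F_i|\le\binom Mk-\binom{M-n+1}k .$$

**Main theorem of [1]** (Theorems 1 and 2 there). *Conjecture R implies that the $\frac1{2e}$-quantile share is universally feasible. For identical valuations, the case $\mathcal F_1=\dots=\mathcal F_n$ of the conjecture suffices.*

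The proof in [1] uses dummy goods, the Kruskal–Katona theorem and the central limit theorem.

Jain, Mizgerd and Ravichandran [5] improved the constant to $1/e$, still assuming the rainbow conjecture. Their proof uses dummy goods, Kruskal–Katona, a Chernoff bound and a perturbation of the inclusion probability. They also proved unconditional feasibility of a weaker, "thinned" share, in which $p$ is replaced by $p/250$. For the original share and general monotone valuations, I know of no earlier unconditional result with $q$ independent of $n$.

### What is new

Each of the following theorems implies the main theorem of [1] in full. Their proofs are independent, and neither uses a lemma from [1] or [5].

**Theorem 1.** *Conjecture R implies that the $(1-1/n)^{n-1}$-quantile share is universally feasible. For identical valuations, the case $\mathcal F_1=\dots=\mathcal F_n$ suffices.*

Here $(1-1/n)^{n-1}>1/e$. The improved constant is essentially that of [5], and the contribution is the proof. It is a single passage to the limit, with no shadows and no tail estimates.

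**Theorem 2.** *Unconditionally, the $\frac15$-quantile share is universally feasible.*

Since $\frac15>\frac1{2e}$, this removes the hypothesis from the main theorem of [1] and answers that paper's main question. The proof is constructive. It also yields a polynomial-time algorithm (Section 5), whose existence was left open in [1]. I do not prove that $1/e$ is feasible unconditionally.

### A reformulation

Given $q$, let

$$\mathcal D_i=\{S\subseteq[m]: v_i(S)<\tau_q(v_i)\}$$

be the family of bundles that agent $i$ rejects. By monotonicity, $\mathcal D_i$ is closed under taking subsets. Since $v_i(X)$ takes finitely many values, the definition of $\tau_q$ gives

$$\mathbb P[X\in\mathcal D_i]<q. \tag{1}$$

We must find an allocation with $S_i\notin\mathcal D_i$ for all $i$. Only these two properties of $\mathcal D_i$ will be used.

## 2. Proof of Theorem 1

Let $q=(1-p)^{n-1}$ and suppose that no allocation is $q$-fair. For large $k$, put $M=(k+1)n\ge m$ and

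$$\mathcal F_i=\Big\{K\in\tbinom{[M]}k:\ K\cap[m]\notin\mathcal D_i\Big\}.$$

There are no pairwise disjoint $K_i\in\mathcal F_i$, since the bundles $K_i\cap[m]$ would extend to a $q$-fair allocation. So for a uniformly random $K\in\binom{[M]}k$, Conjecture R says exactly that

$$\max_i\ \mathbb P\big[K\cap[m]\in\mathcal D_i\big]\ \ge\ \mathbb P\big[K\cap[n-1]=\emptyset\big].$$

Let $k\to\infty$. Since $k/M\to p$, for every fixed $r$ and $T\subseteq[r]$ we have

$$\mathbb P\big[K\cap[r]=T\big]=\binom{M-r}{k-|T|}\Big/\binom Mk\ \longrightarrow\ p^{|T|}(1-p)^{r-|T|}.$$

Hence $\max_i\mathbb P[X\in\mathcal D_i]\ge(1-p)^{n-1}=q$, contradicting (1). If the valuations are identical, so are the families $\mathcal F_i$. ∎

This way of passing from uniform families to product measures is a standard device in extremal set theory; see, for example, [2, 4].

## 3. Proof of Theorem 2

Let $q=1/5$. In a uniformly random allocation, each bundle is distributed as $X$. For $n\le5$ the theorem therefore follows from (1) and the union bound. Assume from now on that $n\ge6$.

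We hand out the goods one at a time and track each agent's conditional probability of ending with a rejected bundle. This follows the method of conditional expectations of Erdős and Selfridge [3]. Greedy potential arguments also appear in online fair division with additive valuations; see [6].

Our potential is built from the continuous increasing function

$$\psi(u)=\begin{cases}2\sqrt{\dfrac u{1-u}},&0\le u\le\frac12,\\[3mm] \dfrac1{1-u},&\frac12\le u<1.\end{cases}$$

Note that $\psi\ge0$, $\psi(1/5)=1$ and $\psi(1-p)=n$. We need one inequality, which is proved in Section 4.

**Lemma.** *Let $0<p\le\frac16$, $0\le b\le a<1$ and $u=(1-p)a+pb$. Let $\Delta\ge\psi(a)-\psi(b)$ and $\theta=\min\{1,(1-p)\Delta\}$. Then*

$$\psi(a)-\psi(u)\le p\Delta\,\big(1+\theta\,(\psi(u)-1)\big). \tag{2}$$

For a concave function, (2) would hold with $\theta=0$. But we need a function that blows up at $1$, so that no agent can be sacrificed. The lemma bounds the resulting error by a multiple of $\psi(u)-1$. The multiple will be the same for all agents, so the total error is nonpositive whenever the average of $\psi$ is below $1$.

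**The invariant.** Suppose goods $1,\dots,j$ have been allocated and agent $i$ holds $S_i\subseteq[j]$. Put

$$u_i=\mathbb P\big[S_i\cup(X\setminus[j])\in\mathcal D_i\big],\qquad \Phi=\sum_{i=1}^n\psi(u_i).$$

We maintain that every $u_i<1$ and that $\Phi<n$. This holds for $j=0$, because $u_i<1/5$ by (1).

**The greedy step.** Let $a_i$ be the next value of $u_i$ if agent $i$ does not receive good $j+1$, and let $b_i$ be its next value if she does. Then $b_i\le a_i$, because $\mathcal D_i$ is closed under taking subsets. Conditioning on whether $j+1\in X$ gives

$$u_i=(1-p)a_i+pb_i .$$

Also $\psi(u_i)\le\Phi<n=\psi(1-p)$. So $u_i<1-p$, and therefore $a_i<1$.

*Give good $j+1$ to an agent who maximizes $\psi(a_i)-\psi(b_i)$.* Call this maximum $\Delta$. Summing (2) over the agents and using $pn=1$, we see that the new potential is

$$\sum_{i=1}^n\psi(a_i)-\Delta\ \le\ \Phi+p\Delta\big(n+\theta(\Phi-n)\big)-\Delta\ =\ \Phi-p\Delta\theta\,(n-\Phi)\ \le\ \Phi. \tag{3}$$

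Thus the invariant is preserved.

When $j=m$, each $u_i$ is the indicator of $S_i\in\mathcal D_i$. Since $u_i<1$, no agent rejects her bundle. ∎

## 4. Proof of the lemma

The right side of (2) is nonnegative, so we may assume $b<a$. Write

$$B=\psi(b)\ <\ s=\psi(u)\ <\ A=\psi(a),$$

and set

$$\delta=A-B,\qquad d=s-B,\qquad R=\frac{A-s}{p\delta}.$$

Then $d=(1-pR)\delta$, and (2) reads $\delta R\le\Delta(1+\theta(s-1))$. We first prove that

$$R\le1+(s-1)\min\{1,d\}. \tag{4}$$

**A formula for $R$.** Let $w(t)=1+t^2/4$ for $0\le t\le2$, and $w(t)=t$ for $t\ge2$. Then $w$ is convex, $w(t)\ge\max\{1,t\}$, and $w(\psi(x))=1/(1-x)$. Write $w[x,y]=\frac{w(y)-w(x)}{y-x}$ for the slope of a chord.

The identity $a-u=p(a-b)$ becomes

$$\frac1{w(s)}-\frac1{w(A)}=p\Big(\frac1{w(B)}-\frac1{w(A)}\Big).$$

Rearranging, and then using convexity, we obtain

$$R=\frac{w[B,A]}{w[s,A]}\cdot\frac{w(s)}{w(B)}\ \le\ \frac{w(s)}{w(B)}. \tag{5}$$

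In particular, if $s<2$ then $R\le2$, so $d\ge\frac23\delta$ and hence $A+B\le2s$.

**Case 1: $s\ge2$.** By (5), $R\le s/\max\{1,B\}$. This is at most $s$. It is also at most $1+d\le1+(s-1)d$, since $s=B+d$. This gives (4).

**Case 2: $A\le2$.** Put $N=(A+s)(4+B^2)$. By (5) and $A+B\le 2s$,

$$R-1=\frac{(A+B)(4+s^2)}{N}-1=\frac{d\,\big(s(A+B)+AB-4\big)}N\le\frac{d\,(3s^2-4)}N.$$

- If $s\ge1$, use $N\ge8s$ and $3s^2-4=4s(s-1)-(s-2)^2$. These give $R-1\le(s-1)d/2$, which implies (4) because $d\le2$.
- If $s<1$, use $N\le(3s-B)(4+B^2)\le12s$ and $3s^2-4=12s(s-1)-(3s-2)^2$. Since $s-1<0$, these give $R-1\le(s-1)d$, which is (4) because $d<1$.

**Case 3: $s<2<A$.** Here $u\ge(1-p)a>\frac5{12}$, so $s>\sqrt{20/7}>\frac53$. It therefore suffices to show that $R\le1+\frac23\min\{1,d\}$.

- If $d\le1$, then (5) gives
$$R-1\le\frac{d\,(s+B)}{4+B^2}\le\frac{d\,(2+B)}{4+B^2}\le\frac23\,d.$$
- If $d\ge1$, then $d\ge s/2$. By convexity, $w[s,A]\ge w'(s)=s/2$, so $w[B,s]=\frac{2s-d}4\le\frac34w[s,A]$. Now $w[B,A]$ is a weighted average of $w[B,s]$ and $w[s,A]$, with weight $d/\delta\ge\frac23$ on the first. Hence $w[B,A]\le\frac56w[s,A]$, and (5) gives $R\le\frac56\cdot2=\frac53$.

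This proves (4).

**From (4) to (2).** Suppose first that $s\ge1$. If $R\le1$, then $\delta R\le\Delta$ and (2) follows. If $R>1$, then $d=(1-pR)\delta\le(1-p)\Delta$. So $\min\{1,d\}\le\theta$, and (2) follows from (4) and $\delta\le\Delta$.

Now suppose that $s<1$. Then $R\le1-(1-s)d\le1$ by (4). Thus $y=(1-p)\delta$ satisfies $y\le d\le s$ and $y\le\theta$. Consequently,

$$yR\ \le\ y\big(1-(1-s)y\big)\ \le\ \theta\big(1-(1-s)\theta\big)\ \le\ (1-p)\Delta\,\big(1-(1-s)\theta\big).$$

The two sides of the middle inequality differ by $(\theta-y)\big(1-(1-s)(\theta+y)\big)$, which is nonnegative because $\theta+y\le1+s$. Dividing by $1-p$ gives (2). ∎

## 5. An efficient algorithm

This section is not needed for either theorem.

**Corollary.** *Fix $q<1/5$. Given value oracles and $\eta\in(0,1)$, a randomized algorithm finds a $q$-fair allocation with probability at least $1-\eta$, in time polynomial in $n$, $m$ and $\log(1/\eta)$.*

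*Proof.* Fix $q'\in(q,1/5)$. Let $t_i$ be the empirical $\frac{q+q'}2$-quantile of $O(\log(n/\eta))$ samples of $v_i(X)$. By Hoeffding's inequality, with probability at least $1-\eta/2$ we have $\tau_q(v_i)\le t_i\le\tau_{q'}(v_i)$ for all $i$. Assume this, and use the families $\mathcal D_i=\{S:v_i(S)<t_i\}$. They satisfy $\mathbb P[X\in\mathcal D_i]<q'$, and any allocation avoiding them is $q$-fair.

If $n\le5$, a random allocation avoids them with probability at least $1-5q'>0$. So $O(\log(2/\eta))$ trials suffice.

If $n\ge6$, put $\gamma=1-\psi(q')>0$, so that initially $\Phi<(1-\gamma)n$. Run the greedy rule with each difference $\psi(a_i)-\psi(b_i)$ estimated to within $\gamma/m$. By (3), each step increases $\Phi$ by at most $2\gamma/m$. Inductively, $\Phi\le(1-\gamma/2)n$ throughout, and the final allocation is $q$-fair.

It remains to obtain the estimates. The bound on $\Phi$ gives $1-u_i\ge(1+\gamma/2)p$, so $b_i\le a_i\le1-\gamma/(2n)$. On $[0,1-\gamma/(4n)]$, the formula for $\psi$ gives

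$$|\psi(x)-\psi(x')|=O(n^2/\gamma^2)\,|x-x'|^{1/2}.$$

It therefore suffices to estimate the $2nm$ probabilities $a_i,b_i$ that arise to inverse-polynomial accuracy. By Hoeffding's inequality, polynomially many fresh samples of $X$ achieve this with total failure probability at most $\eta/2$. ∎
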